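\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prob}[Thm]{Problem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\hT}{\widehat{\mathcal{T}}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bB}{\mathbf{B}^*}
\newcommand{\hn}{\hat{n}}
\newcommand{\vt}{\vartheta}
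\newcommand{\ol}{\overline}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[Positive bases and theta functions]{Positive bases of quantum cluster algebras and theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dual canonical basis of a quantum unipotent coordinate algebra of symmetric Kac--Moody type expands with non-negative coefficients in quantum theta functions. The same holds for the simple modules over quiver Hecke algebras of any symmetrizable type over any field, and for the simple $(q,t)$-characters of any untwisted quantum loop algebra. These results are instances of one theorem: a bar-invariant pointed basis with non-negative structure constants, which contains the cluster monomials of two opposite seeds, is positive in every chamber of the scattering diagram, whether or not mutations reach it. In the skew-symmetric case this characterizes the theta basis as the least such basis. We also identify the transition coefficients with composition multiplicities, and show that the classes of real simple modules over symmetric quiver Hecke algebras are theta functions. The proof adapts to wall-crossing automorphisms the method of propagation of positivity due to Fujita, Hernandez, Oh and Oya.
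\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $\fg$ be a symmetric Kac--Moody algebra and $w$ an element of its Weyl group. The quantum unipotent coordinate algebra $\cA_t(w)$ carries the \emph{dual canonical basis} $\bB(w)$ of Lusztig and Kashiwara \cite{Lus93, Kas91, Kim12}. Its structure constants lie in $\Z_{\ge0}[t^{\pm1/2}]$, and its elements are the classes of simple modules over quiver Hecke algebras in characteristic zero \cite{VV11, Rou12}. The algebra $\cA_t(w)$ is also a quantum cluster algebra \cite{GLS13}, and $\bB(w)$ contains all the quantum cluster monomials \cite{KKKO18, Qin20}. The quantum Grothendieck rings of quantum loop algebras have parallel features, with the simple $(q,t)$-characters in place of the dual canonical basis \cite{Nak04, Her04, FHOO22, FHOO23}.

\subsection{}
These algebras have a second distinguished basis. It consists of the \emph{theta functions} of Gross--Hacking--Keel--Kontsevich \cite{GHKK18}, in the quantum form studied by Davison--Mandel \cite{DM21}. Theta functions count broken lines in a scattering diagram, and their definition uses no representation theory.

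The two bases are related by a unitriangular matrix (cf.~\cite{Qin24a}). They differ already for the Kronecker quiver. There the imaginary elements of the dual canonical basis and of the theta basis are Chebyshev polynomials of the second and of the first kind respectively, and the matrix has entries $0$ and $1$. One is led to the following problem.

\begin{Prob}\label{Prob:main}
Is every element of $\bB(w)$ a linear combination of quantum theta functions with coefficients in $\Z_{\ge0}[t^{\pm1/2}]$?
\end{Prob}

In rank two, positivity questions of this kind were raised by Lee--Li--Rupel--Zelevinsky \cite{LLRZ14} in terms of the greedy basis, which at $t=1$ is the theta basis \cite{CGM17}. For surfaces, the analogous comparison between bands and bracelets is explicit \cite{Thu14, MQ23}. L\^e--Thurston--Yu \cite{LTY21} showed that Chebyshev polynomials of the first kind give a lower bound for the positive bases of product form in skein algebras.

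By a theorem of Mandel \cite{Man17}, an element is a non-negative combination of theta functions exactly when its expansion is positive in every chamber of the scattering diagram. For $\bB(w)$, positivity is known in the chambers that correspond to clusters \cite{KKKO18, KK19}. This answers Problem~\ref{Prob:main} when those chambers are dense, as in finite or affine cluster type. In general it is not enough: in wild rank two, some elements are positive in every cluster without being non-negative combinations of theta functions \cite{LLZ14}. Apart from small cases, $\cA_t(w)$ is of wild cluster type. To our knowledge, the problem was open even at $t=1$ for the group of unitriangular matrices.

\subsection{}
We solve Problem~\ref{Prob:main}, together with its modular, non-symmetric and quantum affine versions.

\begin{Thm}[= Theorem~\ref{Thm:KLR} + Theorem~\ref{Thm:loop}]\label{Thm0:app}
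Each of the following elements is a linear combination of quantum theta functions with coefficients in $\Z_{\ge0}[t^{\pm1/2}]$:
\begin{enumerate}
\item an element of $\bB(w)$, for any symmetric $\fg$ and any $w$;
\item the class in $\cA_t(w)$ of a simple module over a quiver Hecke algebra, for any symmetrizable $\fg$ and any base field;
\item a simple $(q,t)$-character of an untwisted quantum loop algebra of any type.
\end{enumerate}
\end{Thm}

The proof uses little about these bases. Consider a quantum seed admitting a reddening sequence of mutations, and call the seed at the end of the sequence the \emph{opposite seed}. By a \emph{positive basis} we mean a basis of bar-invariant pointed elements which has non-negative structure constants and contains the cluster monomials of the initial seed and of the opposite seed (Definition~\ref{Def:pos}).

\begin{Thm}[= Theorem~\ref{Thm:main} + Corollary~\ref{Cor:least}]\label{Thm0:main}
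Every positive basis expands in quantum theta functions with coefficients in $\Z_{\ge0}[t^{\pm1/2}]$. Up to a power of $t^{1/2}$, each coefficient is a structure constant of the positive basis itself. In the skew-symmetric case, the theta basis is the least positive basis.
\end{Thm}

The last assertion characterizes the theta basis without any reference to scattering diagrams or broken lines. The second one turns the coefficients in Theorem~\ref{Thm0:app}~(1) and~(2) into composition multiplicities of convolution products of simple modules.

\subsection{}
Let us describe the method. In \cite{FHOO22}, Fujita--Hernandez--Oh--Oya transport positivity from simply-laced to non-simply-laced quantum loop algebras along an algebra isomorphism. That isomorphism commutes with the bar involution and matches the standard bases modulo $t$. It is therefore forced to match the canonical bases \cite[Theorem~10.6]{FHOO22}.

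We apply this idea to the wall-crossing automorphism attached to an arbitrary point of the scattering diagram. Beyond the walls there is no second category to compare with, and the Laurent monomials play the role of the second canonical basis. We work up to a fixed order, so that only finitely many walls matter, and proceed in three steps.
\begin{itemize}
\item[(i)] Take the product of a cluster monomial of the initial seed with one of the opposite seed. If its degree lies deep inside a chamber, then wall-crossing to that chamber turns it into a Laurent monomial modulo negative powers of $t$.
\item[(ii)] Bar-invariance then forces the basis element of the same degree to become exactly that monomial.
\item[(iii)] Multiplication by such an element converts Laurent coefficients in the chamber into structure constants.
\end{itemize}
The products in (i) are the standard elements from the theory of triangular bases \cite{BZ14, Qin17}. Step (ii) is the mechanism of \cite{FHOO22}, except that we do not assume Kazhdan--Lusztig type unitriangularity. Positivity in the two opposite seeds replaces it, and this is what allows fields of positive characteristic and non-symmetric types. The device in (iii) is due to Hernandez--Leclerc \cite[Proposition~2.2]{HL10}; see also \cite[Theorem~11.7]{FHOO22}.

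\subsection{}
The estimate in (i) also gives information on the walls themselves.

\begin{Thm}[= Corollary~\ref{Cor:real}]
The class in $\cA_t(w)$ of a real simple module over a symmetric quiver Hecke algebra is a quantum theta function.
\end{Thm}

This would follow from the conjecture that real simple modules are cluster monomials (cf.~\cite{HL10}), which we do not prove.

\subsection{}
The parameter $t$ is essential in step (ii). Our results say nothing about bases that are only defined at $t=1$, such as the Mirkovi\'c--Vilonen basis. For non-symmetric $\fg$ they concern the basis of simple modules and not the dual canonical basis, whose structure constants can be negative.

\subsection*{Organization}
Section~\ref{sec:wall} recalls quantum tori, wall-crossing and theta functions. Section~\ref{sec:pos} introduces positive bases and proves the estimate of step (i). The main theorem is proved in Section~\ref{sec:prop}, and applied to quiver Hecke algebras and quantum loop algebras in Section~\ref{sec:app}. Section~\ref{sec:real} treats real elements.

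\subsection*{Convention}
\begin{itemize}
\item An element of $\Q(t^{1/2})$ is \emph{positive} if it lies in $\Z_{\ge0}[t^{\pm1/2}]$. In particular $0$ is positive. A series is positive if all its coefficients are.
\item The \emph{degree} of a rational function of $t^{1/2}$ is the largest exponent of $t$ in its expansion at $t=\infty$. We put $\deg 0=-\infty$.
\item In the phrase ``for $r\gg0$'', the lower bound on the integer $r$ may depend on all the data fixed before.
\end{itemize}

\section{Wall-crossing and theta functions}\label{sec:wall}

This section fixes the notation for quantum tori and collects the facts on scattering diagrams that we need. Its contents are known.

\subsection{Quantum tori}
Let $J=J_e\sqcup J_f$ be a finite set, split into exchangeable and frozen indices. Put $M=\Z^J$, with standard basis $\{e_j\}_{j\in J}$, and $M_\R=M\otimes\R$. We fix a compatible pair $(\Lambda,\tB)$ in the sense of \cite{BZ05}. Thus $\Lambda$ is an integral skew-symmetric form on $M$, and $\tB$ is an integral $J\times J_e$-matrix such that
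\[
\Lambda(\tB e_i,e_j)=\kappa_i\delta_{i,j}\qquad(i\in J_e,\ j\in J)
\]
for some positive integers $\kappa_i$. In particular $\tB$ is injective. We speak of the \emph{skew-symmetric case} when all the $\kappa_i$ are equal.

Let $Q=\Z_{\ge0}^{J_e}$. For $n\in Q$ and $\theta\in M_\R$, we write
\[
|n|=\sum_i n_i,\qquad \hn=\tB n,\qquad \ang{n,\theta}=\Lambda(\hn,\theta)=\sum_{i\in J_e}\kappa_in_i\theta_i .
\]
The quantum torus has a basis $\{X^m\}_{m\in M}$ over $\Q(t^{1/2})$, with
\begin{equation}\label{eq:torus}
X^mX^{m'}=t^{\Lambda(m,m')/2}X^{m+m'}.
\end{equation}
Its completion $\hT$ consists of the finite sums of series $\sum_{n\in Q}c_nX^{p+\hn}$ with $p\in M$. We put $y^n=X^{\hn}$, and denote by $[X^m]f$ the coefficient of $X^m$ in $f$. The \emph{bar involution} is the anti-involution of $\hT$ which inverts $t^{1/2}$ and fixes every $X^m$. A series is bar-invariant if and only if each of its coefficients is.

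A series $\sum_nc_nX^{p+\hn}$ is \emph{$p$-pointed} if $c_0=1$. For two $p$-pointed series, $f\equiv_df'$ means that the coefficients of $X^{p+\hn}$ agree for $|n|\le d$. If $f$ is $p$-pointed and $f'$ is $p'$-pointed, the normalized product
\[
f*f'=t^{-\Lambda(p,p')/2}ff'
\]
is $(p+p')$-pointed.

The $0$-pointed series form a group $\GG$. Conjugation by an element of $\GG$ preserves $p$-pointedness and the relations $\equiv_d$. We call $g\in\GG$ \emph{unitary} if $\ol g=g^{-1}$. Conjugation by a unitary element commutes with the bar involution.

\subsection{Charts}
Fix a unitary element $\EE\in\GG$. The following factorization is due to Kontsevich--Soibelman \cite{KS14}.

\begin{Lem}\label{Lem:fac}
For each $\theta\in M_\R$ there is a unique factorization $\EE=U_\theta V_\theta$ in $\GG$ such that $U_\theta-1$ only involves $y^n$ with $\ang{n,\theta}<0$, and $V_\theta-1$ only involves $y^n$ with $\ang{n,\theta}\ge0$. Both factors are unitary. Modulo $\equiv_d$, they only depend on the set $\{n\in Q\mid |n|\le d,\ \ang{n,\theta}<0\}$.
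\end{Lem}

\begin{proof}
For $n\ne0$, the coefficient of $y^n$ in a product $UV$ is the sum of its coefficients in $U$ and in $V$, plus an expression in coefficients of lower order. Exactly one of the first two is allowed to be non-zero. Induction on $|n|$ gives existence, uniqueness and the last assertion. Each support condition defines a bar-stable subgroup of $\GG$. Since $\EE=\ol{\EE}{}^{-1}=\ol{U_\theta}{}^{-1}\,\ol{V_\theta}{}^{-1}$, uniqueness shows that both factors are unitary.
\end{proof}

\begin{Def}
The \emph{chart} at $\theta\in M_\R$ is the automorphism
\[
\iota_\theta(f)=U_\theta^{-1}fU_\theta
\]
of $\hT$. It commutes with the bar involution.
\end{Def}

On the \emph{positive chamber}, where $\theta_i>0$ for all $i\in J_e$, the chart is the identity $\iota_+$. On the \emph{negative chamber}, where $\theta_i<0$ for all $i \in J_e$, it is $\iota_-(f)=\EE^{-1}f\EE$.

\subsection{The cluster scattering diagram}\label{ssec:cluster}
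We refer to \cite{KS14, GHKK18, Man21, DM21} for this subsection. A wall is a codimension one cone in a hyperplane $n^\perp\subset M_\R$, where $n\in Q$ is primitive, equipped with a unitary series $W$ in $y^n$. Crossing it from the side $\ang{n,\cdot}>0$ acts by $f\mapsto W^{-1}fW$. The \emph{quantum cluster scattering diagram} is the consistent diagram whose incoming walls are the hyperplanes $e_i^\perp$ $(i\in J_e)$ with the quantum dilogarithms
\[
\exp\Bigl(\sum_{k\ge1}\frac{(-1)^k}{k}\,\frac{y^{ke_i}}{t^{k\kappa_i/2}-t^{-k\kappa_i/2}}\Bigr).
\]
Whenever we speak of clusters or theta functions, $\EE$ is the ordered product of the series met along a path from the positive chamber to the negative one.

For generic $\theta$, take a path made of two line segments which meet at $\theta$. The first segment only crosses walls with $\ang{n,\theta}<0$, and the second only walls with $\ang{n,\theta}>0$. By Lemma~\ref{Lem:fac}, $\iota_\theta$ is thus the wall-crossing automorphism from the positive chamber to $\theta$.

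We use three facts.
\begin{enumerate}
\renewcommand{\theenumi}{\rm S\arabic{enumi}}
\item\label{S1} Suppose that the seed admits a reddening sequence. Then $\EE$ is the product of quantum dilogarithms attached to this sequence \cite{Kel11}. The exchangeable variables of the last seed, which we call the \emph{opposite seed}, are $\EE X^{g_i}\EE^{-1}$ $(i\in J_e)$. Here the $g_i\in M$ satisfy $(g_i)_j=-\delta_{i,j}$ for $j\in J_e$.
\item\label{S2} The \emph{quantum theta function} $\vt_p$ $(p\in M)$ is $p$-pointed. For very general $\theta$, the series $\iota_\theta(\vt_p)$ is the sum of the final monomials of the broken lines with initial exponent $p$ and endpoint $\theta$. A segment of a broken line with exponent $m$ has velocity $-m$. A bend occurs on a wall in some $n^\perp$, and adds a positive multiple of $\hn$ to the exponent.
\item\label{S3} At $t=1$, the $\iota_\theta$ and the $\vt_p$ specialize to those of \cite{GHKK18}, and each $\iota_\theta(\vt_p)|_{t=1}$ has non-negative coefficients. In the skew-symmetric case, the $\vt_p$ are bar-invariant, have positive structure constants, and include the quantum cluster monomials \cite{DM21}.
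\end{enumerate}

\subsection{Theta coefficients}
Any $p$-pointed series $f$ has a unique expansion $f=\sum_{n\in Q}\beta_{p+\hn}\vt_{p+\hn}$. Its coefficients can be read off in the charts, as in \cite[Proposition~6.4]{GHKK18} and \cite{Man17}.

\begin{Lem}\label{Lem:coef}
We have $[X^m]\iota_m(\vt_p)=\delta_{m,p}$. Hence $\beta_m=[X^m]\iota_m(f)$ in the expansion above.
\end{Lem}

\begin{proof}
As $\iota_m(\vt_p)$ is $p$-pointed, we may assume that $m=p+\hn$ with $d=|n|>0$. Let $\theta=m+\rho$, where $\rho$ is a small and very general point of the positive chamber. Then $U_\theta\equiv_dU_m$ by Lemma~\ref{Lem:fac}, so we may replace $\iota_m$ by $\iota_\theta$. A broken line contributing to $[X^m]\iota_\theta(\vt_p)$ has a last bend, which lies on a hyperplane $n'^\perp$ with $0<|n'|\le d$. This bend also lies on the ray $\theta+\R_{\ge0}m$. But $\ang{n',\cdot}$ is negative on the ray if $\ang{n',m}<0$, and positive on it otherwise. So there is no such broken line.
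\end{proof}

\begin{Rem}
Lemma~\ref{Lem:coef} determines the pointed series $\vt_p$. Outside the skew-symmetric case, the reader may therefore take the product in (\ref{S1}) as the definition of $\EE$ and Lemma~\ref{Lem:coef} as the definition of $\vt_p$.
\end{Rem}

\section{Positive bases}\label{sec:pos}

In this section we define positive bases, relate their structure constants to their coefficients in a chart, and estimate the standard products. The unitary element $\EE$ is arbitrary.

\subsection{Definition}
Fix vectors $g_i\in M$ $(i\in J_e)$ with $(g_i)_j=-\delta_{i,j}$ for $j\in J_e$. In the situation of (\ref{S1}) we take the vectors given there. Put
\[
M_+=\sum_{j\in J}\Z_{\ge0}e_j,\qquad M_-=\sum_{i\in J_e}\Z_{\ge0}g_i+\sum_{j\in J_f}\Z_{\ge0}e_j .
\]
Each of these monoids is generated by a basis of $M$.

\begin{Def}\label{Def:pos}
Let $M^\circ\subset M$ be a submonoid containing $M_+$ and $M_-$. A family $\bS=\{S_p\}_{p\in M^\circ}$ in $\hT$ is a \emph{positive basis} if the following conditions hold.
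\begin{enumerate}
\renewcommand{\theenumi}{\rm B\arabic{enumi}}
\item\label{B1} Each $S_p$ is $p$-pointed and bar-invariant.
\item\label{B2} We have $S_p=X^p$ for $p\in M_+$, and $S_p=\EE X^p\EE^{-1}$ for $p\in M_-$.
\item\label{B3} For $p,p'\in M^\circ$ we have $S_pS_{p'}=\sum_mc^m_{p,p'}S_m$ with positive $c^m_{p,p'}$. Here $m$ runs over the elements of $M^\circ$ of the form $p+p'+\hn$.
\end{enumerate}
\end{Def}

The sum in (\ref{B3}) may be infinite. In the situation of (\ref{S1}), condition (\ref{B2}) says that $\bS$ contains the cluster monomials of the initial seed and of the opposite seed. We fix a positive basis $\bS$ until the end of Section~\ref{sec:prop}.

\subsection{Laurent coefficients as structure constants}

\begin{Lem}\label{Lem:transfer}
Let $\iota$ be a chart, $d\ge0$ and $\pi\in M$. Assume that for every $m\in M$ we have
\begin{equation}\label{eq:mono}
r\pi+m\in M^\circ\quad\text{and}\quad\iota(S_{r\pi+m})\equiv_dX^{r\pi+m}\qquad\text{for }r\gg0 .
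\end{equation}
Let $p\in M^\circ$ and $m=p+\hn$ with $|n|\le d$. Then, for $r\gg0$,
\begin{equation}\label{eq:formula}
[X^m]\iota(S_p)=t^{-r\Lambda(\pi,m)/2}\,c^{\,r\pi+m}_{r\pi,\,p}.
\end{equation}
In particular this coefficient is positive.
\end{Lem}

\begin{proof}
Apply $\iota$ to the expansion of $S_{r\pi}S_p$ given by (\ref{B3}). Use \eqref{eq:mono} for the vector $0$ and for the finitely many vectors $p+\hn'$ with $|n'|\le d$. We obtain
\[
X^{r\pi}\,\iota(S_p)=\sum_{|n'|\le d}c^{\,r\pi+p+\hn'}_{r\pi,\,p}X^{r\pi+p+\hn'}
\]
up to terms $X^{r\pi+p+\hn'}$ with $|n'|>d$. Now compare the coefficients of $X^{r\pi+m}$, using \eqref{eq:torus}.
\end{proof}

\begin{Cor}\label{Cor:pm}
The series $\iota_+(S_p)$ and $\iota_-(S_p)$ are positive for all $p\in M^\circ$.
\end{Cor}

\begin{proof}
Let $\pi_\pm$ be the sum of the basis vectors generating $M_\pm$. For any $m\in M$, we have $r\pi_\pm+m\in M_\pm$ for $r\gg0$. By (\ref{B2}), the pair $(\iota_\pm,\pi_\pm)$ satisfies \eqref{eq:mono} for every $d$.
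\end{proof}

\subsection{Standard products}

\begin{Def}
A vector $\pi\in M$ is \emph{interior} if $\pi=a+b$ with $a\in\Z_{>0}^J$ and $b\in M_-$. It is \emph{$d$-generic} if $\ang{n,\pi}\ne0$ whenever $0<|n|\le d$.
\end{Def}

\begin{Lem}\label{Lem:pi}
For any $\theta\in M_\R$ and $d\ge0$, there is an interior $d$-generic vector $\pi$ with $U_\pi\equiv_dU_\theta$.
\end{Lem}

\begin{proof}
Add to $\theta$ a small point of the positive chamber so as to get a rational vector, and clear denominators. This gives $\pi'\in M$ such that, for $0<|n|\le d$, the number $\ang{n,\pi'}$ is negative if $\ang{n,\theta}<0$ and positive otherwise. Take a large integer $k$. Put $b=k\sum_ig_i$, and define $a$ by $a_i=\pi'_i+k$ for $i\in J_e$ and $a_j=1$ for $j\in J_f$. Then $\pi=a+b$ is interior and has the same exchangeable coordinates as $\pi'$. We conclude by Lemma~\ref{Lem:fac}.
\end{proof}

Fix an interior vector $\pi=a+b$ and a vector $m\in M$. For $r\gg0$ we have $ra+m\in M_+$ and $rb\in M_-$, and hence $r\pi+m\in M^\circ$. We define the \emph{standard product}
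\[
E_r=S_{ra+m}*S_{rb}.
\]
By (\ref{B1}) and (\ref{B3}), it has an expansion
\begin{equation}\label{eq:E}
E_r=S_{r\pi+m}+\sum_{n\ne0}\gamma_{r,n}\,S_{r\pi+m+\hn}\qquad\text{with positive }\gamma_{r,n}.
\end{equation}

\begin{Prop}\label{Prop:est}
Let $n\in Q\setminus\{0\}$. Then
\[
[X^{r\pi+m+\hn}]\,\iota_\pi(E_r)=\eta_n+\varepsilon_{r,n},
\]
where $\eta_n\in\Q(t^{1/2})$ is independent of $r$, and $\deg\varepsilon_{r,n}\to-\infty$ as $r\to\infty$. Moreover, $\eta_n=0$ if $\ang{n,\pi}\ne0$.
\end{Prop}

\begin{proof}
Write $U=U_\pi$, $V=V_\pi$, $a'=ra+m$ and $b'=rb$. By (\ref{B2}) and the identity $\EE^{-1}U=V^{-1}$, we have
\[
\iota_\pi(E_r)=t^{-\Lambda(a',b')/2}\;U^{-1}\,X^{a'}\,\EE\,X^{b'}\,V^{-1}.
\]
Expand the three series $U^{-1}$, $\EE$ and $V^{-1}$, whose coefficients do not depend on $r$. The coefficient in question is a finite sum over the decompositions $n=n_1+n_2+n_3$, where $y^{n_1}$, $y^{n_2}$ and $y^{n_3}$ occur in $U^{-1}$, $\EE$ and $V^{-1}$ respectively. By \eqref{eq:torus},
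\[
t^{-\Lambda(a',b')/2}\,y^{n_1}X^{a'}y^{n_2}X^{b'}y^{n_3}=t^{(r\sigma+\sigma_0)/2}\,X^{r\pi+m+\hn},
\]
where $\sigma_0$ is independent of $r$ and
\[
\sigma=\ang{n_1,\pi}-\ang{n_2,a-b}-\ang{n_3,\pi}.
\]
We examine the three terms.
\begin{itemize}
\item If $n_1\neq0$, then $\ang{n_1,\pi}<0$ by the support condition on $U$.
\item If $n_2\ne0$, then $\ang{n_2,a-b}>0$, because $a_i>0\ge b_i$ for $i\in J_e$.
\item We have $\ang{n_3,\pi}\ge0$ by the support condition on $V$.
\end{itemize}
Hence $\sigma<0$, unless $n_1=n_2=0$ and $\ang{n,\pi}=0$, in which case $\sigma=0$. Let $\eta_n$ be the contribution of this exceptional decomposition, and $\varepsilon_{r,n}$ the sum of all the others.
\end{proof}

\section{Propagation of positivity}\label{sec:prop}

We now prove the main theorem. The central point is that, deep inside a chamber, the chart turns any positive basis into the basis of Laurent monomials.

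\subsection{Basis elements deep inside a chamber}

\begin{Thm}\label{Thm:deep}
Let $\pi$ be interior and $d$-generic. For every $m\in M$, we have
\[
\iota_\pi(S_{r\pi+m})\equiv_dX^{r\pi+m}\qquad\text{for }r\gg0 .
\]
\end{Thm}

\begin{proof}
Write $\iota=\iota_\pi$, $U=U_\pi$ and $V=V_\pi$. We prove the assertion with $\equiv_k$ in place of $\equiv_d$, for all $m$ at once, by induction on $k\le d$. The case $k=0$ is (\ref{B1}).

Let $1\le k\le d$. Fix $m$, take $r\gg0$, and put $p=r\pi+m$. By the induction hypothesis,
\begin{equation}\label{eq:ind}
\iota(S_p)=X^p+\sum_{|n|\ge k}c_nX^{p+\hn}.
\end{equation}
Fix $n$ with $|n|=k$. We must show that $c_n=0$. Note that $c_n$ is bar-invariant, since $S_p$ is bar-invariant and $\iota$ commutes with the bar involution.

First we show that $c_n$ is positive. We have
\[
\iota_+(S_p)=U\,\iota(S_p)\,U^{-1},\qquad \iota_-(S_p)=V^{-1}\,\iota(S_p)\,V .
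\]
There are no terms of order between $0$ and $k$ in \eqref{eq:ind}, so
\begin{align*}
[X^{p+\hn}]\,\iota_+(S_p)&=c_n+[X^{p+\hn}]\,(UX^pU^{-1}),\\
[X^{p+\hn}]\,\iota_-(S_p)&=c_n+[X^{p+\hn}]\,(V^{-1}X^pV).
\end{align*}
If $\ang{n,\pi}>0$, the last term in the first line vanishes by the support condition on $U$. If $\ang{n,\pi}<0$, the last term in the second line vanishes by the support condition on $V$. One of these cases occurs because $\pi$ is $d$-generic. Thus $c_n$ is a coefficient of $\iota_+(S_p)$ or of $\iota_-(S_p)$, and it is positive by Corollary~\ref{Cor:pm}.

Next we bound $c_n$ from above. Apply $\iota$ to \eqref{eq:E} and take the coefficient of $X^{p+\hn}$. The terms $S_{p+\hn'}$ with $0<|n'|<k$ contribute nothing, by the induction hypothesis for the finitely many vectors $m+\hn'$. Therefore
\[
c_n+\gamma_{r,n}=[X^{p+\hn}]\,\iota(E_r).
\]
As $\ang{n,\pi}\ne0$, Proposition~\ref{Prop:est} shows that the right hand side has negative degree for $r\gg0$. Both $c_n$ and $\gamma_{r,n}$ are positive, so there is no cancellation between them, and $c_n$ has negative degree too. A bar-invariant Laurent polynomial of negative degree is zero. Hence $c_n=0$.
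\end{proof}

\subsection{The main theorem}

\begin{Thm}\label{Thm:main}
Let $\bS$ be a positive basis and $p\in M^\circ$.
\begin{enumerate}
\item\label{main:chart} The series $\iota_\theta(S_p)$ is positive for every $\theta\in M_\R$.
\end{enumerate}
Assume moreover that $\EE$ comes from the cluster scattering diagram, and write $S_p=\sum_m\beta_{p,m}\vt_m$.
\begin{enumerate}
\setcounter{enumi}{1}
\item\label{main:theta} All the $\beta_{p,m}$ are positive. More precisely, let $m=p+\hn$ and $d=|n|$, and let $\pi$ be an interior $d$-generic vector with $U_\pi\equiv_dU_m$. Then
\begin{equation}\label{eq:beta}
\beta_{p,m}=t^{-r\Lambda(\pi,m)/2}\,c^{\,r\pi+m}_{r\pi,\,p}\qquad\text{for }r\gg0 .
\end{equation}
If $S_p$ is a Laurent polynomial, only finitely many $\beta_{p,m}$ are non-zero.
\item\label{main:deep} If $\pi$ is interior and $d$-generic, and $m\in M$, then $S_{r\pi+m}\equiv_d\vt_{r\pi+m}$ for $r\gg0$.
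\end{enumerate}
\end{Thm}

\begin{proof}
Let $d\ge0$, and choose $\pi$ for $\theta$ and $d$ as in Lemma~\ref{Lem:pi}. Then $\iota_\theta(S_p)\equiv_d\iota_\pi(S_p)$. By Theorem~\ref{Thm:deep}, the pair $(\iota_\pi,\pi)$ satisfies \eqref{eq:mono}. So Lemma~\ref{Lem:transfer} shows that the coefficients of $\iota_\theta(S_p)$ of order at most $d$ are positive and given by \eqref{eq:formula}. Since $d$ is arbitrary, (\ref{main:chart}) follows.

Taking $\theta=m$ and using Lemma~\ref{Lem:coef}, we obtain \eqref{eq:beta}. By (\ref{S3}), there is no cancellation in $\sum_m\beta_{p,m}\vt_m$ at $t=1$. Hence $X^m$ occurs in $S_p$ whenever $\beta_{p,m}\ne0$. This proves (\ref{main:theta}).

For (\ref{main:deep}), let $m'=r\pi+m+\hn$ with $|n|\le d$. For $r\gg0$, the numbers $\ang{n',m'}$ and $\ang{n',\pi}$ have the same sign whenever $0<|n'|\le d$. So $U_{m'}\equiv_dU_\pi$. By Lemma~\ref{Lem:coef} and Theorem~\ref{Thm:deep},
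\[
\beta_{r\pi+m,\,m'}=[X^{m'}]\,\iota_\pi(S_{r\pi+m})=\delta_{n,0}.\qedhere
\]
\end{proof}

\begin{Rem}
The genericity of $\pi$ is needed in (\ref{main:deep}). For the Kronecker quiver, the dual canonical basis and the theta basis differ in order two all along the imaginary ray.
\end{Rem}

\begin{Cor}\label{Cor:least}
Consider a skew-symmetric seed admitting a reddening sequence. Then $\{\vt_p\}_{p\in M}$ is a positive basis. It is the only positive basis indexed by $M$ in which every positive basis has an expansion with positive coefficients.
\end{Cor}

\begin{proof}
The theta functions form a positive basis by (\ref{S1})--(\ref{S3}), and they have the stated property by Theorem~\ref{Thm:main}. Let $\{S_p\}_{p\in M}$ be another positive basis with this property. The two transition matrices are unitriangular, mutually inverse, and have positive entries. Such matrices are equal to the identity.
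\end{proof}

\section{Applications to representation theory}\label{sec:app}

In this section we check that the bases in Theorem~\ref{Thm0:app} are positive bases in the sense of Definition~\ref{Def:pos}.

\subsection{Quiver Hecke algebras}
Let $\fg$ be a symmetrizable Kac--Moody algebra, with fundamental weights $\varpi_i$. Fix a reduced word $(i_1,\dots,i_\ell)$ for an element $w$ of its Weyl group, and put $w_k=s_{i_1}\cdots s_{i_k}$ and $J=\{1,\dots,\ell\}$. Among the positions carrying the letter $i_k$, let $k^{\min}$ and $k^{\max}$ be the first and the last, and let $k^-$ and $k^+$ be those just before and just after $k$. We set $k^-=0$ if $k=k^{\min}$, and $e_0=0$. The index $k$ is frozen if $k=k^{\max}$.

Let $\cA_t(w)$ be the quantum unipotent coordinate algebra over $\Z[t^{\pm1/2}]$. For $j\le k$ with $i_j=i_k=i$, we denote by $D[j,k]\in\cA_t(w)$ the normalized quantum minor attached to the extremal weights $w_k\varpi_i$ and $w_{j-1}\varpi_i$. Finally, let $R$ be a quiver Hecke algebra of type $\fg$ over a field $\kk$, and let $\Cc_w$ be the monoidal category of finite-dimensional graded $R$-modules attached to $w$ in \cite{KKOP18}. We need the following known results.

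\begin{Thm}\label{Thm:known}\hfill
\begin{enumerate}
\item\label{k:cl} {\rm\cite{GLS13, GY21}} The algebra $\cA_t(w)$ is the quantum cluster algebra, with non-inverted frozen variables, of a seed with cluster $X^{e_k}=D[k^{\min},k]$. Each $D[j,k]$ is a quantum cluster variable and is $(e_k-e_{j^-})$-pointed. The ordered monomials in $D[1,1],\dots,D[\ell,\ell]$ form a basis of $\cA_t(w)$.
\item\label{k:red} {\rm\cite{GLS13, SW21, Qin20}} This seed admits a reddening sequence. The exchangeable variables of the opposite seed are the $D[k^+,k^{\max}]$ for $k\in J_e$.
\item\label{k:cat} {\rm\cite{KL09, Rou08, KKOP18}} After adjoining $t^{1/2}$, the Grothendieck ring of $\Cc_w$ is $\cA_t(w)$. The normalized classes of self-dual simple modules form a bar-invariant basis $\bS_R(w)$ with positive structure constants.
\item\label{k:det} {\rm\cite{KKOP18, KKOP21, KKOP24}} Each $D[j,k]$ is the class of a real simple module. Within the initial cluster, and within the opposite cluster, these modules commute, so that the cluster monomials of both seeds belong to $\bS_R(w)$. The convolution of a frozen one with any simple module of $\Cc_w$ is simple.
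\item\label{k:can} {\rm\cite{VV11, Rou12}} If $\fg$ is symmetric, $\kk$ has characteristic zero and $R$ has the geometric parameters, then $\bS_R(w)$ is the normalized dual canonical basis $\bB(w)$.
\end{enumerate}
\end{Thm}

\begin{Prop}\label{Prop:KLR}
The basis $\bS_R(w)$ is a positive basis, with $M^\circ=\sum_k\Z_{\ge0}(e_k-e_{k^-})$.
\end{Prop}

\begin{proof}
In view of Theorem~\ref{Thm:known}, it remains to show that the elements of $\bS_R(w)$ are pointed, with one element for each $p\in M^\circ$. This is contained in \cite{KK19, KKOP24}, but here is a direct argument.

Let $S\in\bS_R(w)$. It is a Laurent polynomial in the initial cluster. If $a\in M_+$ has large coordinates, then $X^aS$ is a combination of the $X^m$ with $m\in M_+$. This is its expansion in $\bS_R(w)$, so $S$ has positive Laurent coefficients.

For $p\in M^\circ$, let $F_p$ be the ordered monomial in the $D[k,k]$ which is $p$-pointed after normalization. It is a combination of elements of $\bS_R(w)$ with positive coefficients, and there is no cancellation in the resulting sum of Laurent polynomials. Hence each element that occurs only involves monomials $X^{p+\hn}$. Exactly one of them, say $S_p$, involves $X^p$, and it does so with a power of $t^{1/2}$ as coefficient. This power is $1$ by bar-invariance. Thus $S_p$ is $p$-pointed, and the $S_p$ are pairwise distinct. The weight spaces of $\cA_t(w)$ have finite rank, and $S_p$ has the same weight as $F_p$. Since the $F_p$ form a basis, the $S_p$ exhaust $\bS_R(w)$.
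\end{proof}

We write $L(p)$ for the simple module with class $S_p$.

\begin{Thm}\label{Thm:KLR}
Every element of $\bS_R(w)$ is a finite sum $S_p=\sum_m\beta_{p,m}\vt_m$ with $\beta_{p,m}\in\Z_{\ge0}[t^{\pm1/2}]$. In particular, Problem~\ref{Prob:main} has an affirmative answer. With $\pi$ as in \eqref{eq:beta} and $r\gg0$, the coefficient $\beta_{p,m}$ is, up to a power of $t^{1/2}$, the graded multiplicity
\[
[\,L(r\pi)\circ L(p):L(r\pi+m)\,].
\]
\end{Thm}

\begin{proof}
Combine Proposition~\ref{Prop:KLR}, Theorem~\ref{Thm:main} and Theorem~\ref{Thm:known}~(\ref{k:can}).
\end{proof}

\begin{Rem}
The theta functions do not depend on $R$. By Theorem~\ref{Thm:main}~(\ref{main:deep}), the classes of $L(r\pi+m)$ over any two fields therefore agree up to order $d$, when $\pi$ is interior and $d$-generic and $r\gg0$.
\end{Rem}

\subsection{Quantum loop algebras}
Let now $\fg$ be a finite-dimensional simple Lie algebra, with minimal symmetrizer $(d_i)_{i\in I}$. We use the notation of \cite{FHOO22}. The quantum Grothendieck ring lies in a quantum torus with variables $Y_{i,s}$, $(i,s)\in\widehat I$. It has a basis of simple $(q,t)$-characters $L_t(m)$, indexed by the dominant monomials $m$.

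Fix integers $u\le v$, and put $J=\{(i,s)\in\widehat I\mid u\le s\le v\}$. Let $\cK_{t,J}$ be the span of the $L_t(m)$ such that $m$ only involves variables indexed by $J$. It is a subalgebra, and the truncation $(\cdot)_{\le v}$ embeds it in the quantum torus on these variables \cite[Section~5]{FHOO22}. This torus is that of the Hernandez--Leclerc seed \cite{HL16, FHOO23}. The cluster variable at $(i,s)$ is the bar-invariant monomial $\prod_kY_{i,s+2kd_i}$, where $k\ge0$ and $s+2kd_i\le v$. It is exchangeable if $s-2d_i\ge u$, and then $y^{e_{(i,s)}}$ is the bar-invariant monomial $A_{i,s-d_i}^{-1}$.

\begin{Thm}\label{Thm:loop}
For any $\fg$ and $u\le v$, each $L_t(m)_{\le v}$ with $L_t(m)\in\cK_{t,J}$ is a finite linear combination of the quantum theta functions of this seed, with coefficients in $\Z_{\ge0}[t^{\pm1/2}]$.
\end{Thm}

\begin{proof}
We check Definition~\ref{Def:pos}, with $M^\circ$ the monoid of dominant monomials. Condition (\ref{B1}) holds by the construction of the $L_t(m)$ \cite{Nak04, Her04}. The mutations given by the $T$-systems form a reddening sequence \cite{HL16, SW21}, and every quantum cluster monomial is a truncated simple $(q,t)$-character \cite{FHOO23}. This gives (\ref{B2}). Condition (\ref{B3}) is the positivity of the structure constants, which is due to \cite{Nak04, VV03} for simply-laced $\fg$ and to \cite[Corollary~10.7]{FHOO22} in general. So Theorem~\ref{Thm:main} applies.
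\end{proof}

For a given $m$, the truncation leaves $L_t(m)$ unchanged once $v$ is large. At $t=1$, Theorem~\ref{Thm:loop} concerns the $q$-characters of simple modules whenever these are the specializations of the $L_t(m)$. This includes the types $\mathrm{ADE}$ \cite{Nak04}, $\mathrm B$ \cite{FHOO22} and $\mathrm C$ \cite{FQ26}.

\begin{Rem}
By its definition, a triangular basis in the sense of \cite{Qin17} satisfies (\ref{B1}) and (\ref{B2}). Theorem~\ref{Thm:main} thus applies to it as soon as its structure constants are positive. This covers skew-symmetric acyclic cluster algebras \cite{KQ14}; see \cite{Qin24b} for many further examples from Lie theory. In skew-symmetric rank two, we conclude with \cite{CGM17} that at $t=1$ the triangular basis is a non-negative combination of greedy elements.
\end{Rem}

\section{Further results on real elements}\label{sec:real}

In this last section we apply Proposition~\ref{Prop:est} to vectors which need not be generic. The term $\eta_n$ can then be non-zero, but it does not grow with $r$.

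\begin{Thm}\label{Thm:real}
Let $\bS$ be a positive basis. Let $p$ be an interior vector such that $S_p^r=S_{rp}$ for all $r\ge1$. Then $\iota_p(S_p)=X^p$. If $\EE$ comes from the cluster scattering diagram, then $S_p=\vt_p$.
\end{Thm}

\begin{proof}
Fix $n\ne0$, and put $c_r=[X^{rp+\hn}]\,\iota_p(S_{rp})$. Each $c_r$ is bar-invariant, and it is positive by Theorem~\ref{Thm:main}~(\ref{main:chart}). Expanding the $r$-th power of the positive series $\iota_p(S_p)$, we get
\begin{equation}\label{eq:growth}
c_r|_{t=1}\ \ge\ r\cdot c_1|_{t=1}.
\end{equation}

Now form the standard product $E_r$ with $\pi=p$ and $m=0$. By \eqref{eq:E} and Theorem~\ref{Thm:main}~(\ref{main:chart}), the series $\iota_p(E_r)-\iota_p(S_{rp})$ is positive. So $c_r$ is bounded above, coefficient by coefficient, by the Laurent polynomial $\eta_n+\varepsilon_{r,n}$ of Proposition~\ref{Prop:est}. For $r\gg0$, the terms of non-negative degree in this polynomial are those in the expansion of $\eta_n$ at $t=\infty$. They are finite in number and independent of $r$. As $c_r$ is bar-invariant, $c_r|_{t=1}$ is therefore bounded. By \eqref{eq:growth} we get $c_1=0$, which proves that $\iota_p(S_p)=X^p$.

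For the second assertion, we have
\[
X^p=\sum_m\beta_{p,m}\,\iota_p(\vt_m).
\]
At $t=1$ there is no cancellation on the right, by Theorem~\ref{Thm:main}~(\ref{main:theta}) and (\ref{S3}). Since $\iota_p(\vt_m)$ is $m$-pointed, $\beta_{p,m}$ vanishes at $t=1$ for $m\ne p$. Being positive, it is zero.
\end{proof}

\begin{Cor}\label{Cor:real}
Let $L(p)\in\Cc_w$ be a simple module all of whose convolution powers are simple. Then $S_p=\vt_p$. This applies to every real simple module of $\Cc_w$ when $R$ is symmetric.
\end{Cor}

\begin{proof}
Choose $f\in\sum_{j\in J_f}\Z_{\ge0}e_j$ so large that $p+f$ is interior. By Theorem~\ref{Thm:known}~(\ref{k:det}), we have $X^{rf}*S_{rp}=S_{r(p+f)}$ for all $r\ge1$. The element $X^f$ commutes with every $y^n$, so $S_{p+f}^r=S_{r(p+f)}$. Theorem~\ref{Thm:real} gives $X^f*S_p=\vt_{p+f}$. Moreover $\iota_{m+f}=\iota_m$ for all $m$, and hence $\vt_{p+f}=X^f*\vt_p$ by Lemma~\ref{Lem:coef}. Thus $S_p=\vt_p$. For symmetric $R$, all the powers of a real simple module are simple \cite{KKKO15}.
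\end{proof}

\end{document}
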